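# Nonlinear stability of the 2-D compressible Couette flow beyond the formation of shocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Couette flow for the isentropic compressible Navier–Stokes equations on $\mathbb T\times\mathbb R$, with small viscosity $\nu$ and a genuinely nonlinear pressure law. Li, Wang and Zhang proved stability under Sobolev perturbations of size $\nu$. We lower the exponent from $1$ to any number above $2/3$, and to any number above $5/8$ for perturbations with zero horizontal mean. For data of size $\nu^\beta$ with $5/8<\beta<5/6$, sound waves steepen into viscous shocks, and we show that the gradient can reach $\nu^{8\beta/5-1+o(1)}$ and no more. Hence $5/8$ is the sharp exponent for the gradient to remain polynomially small. The proof combines an Oleinik-type inequality with a negative-order energy estimate that needs only a one-sided gradient bound at the rate $1/t$.

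## 1. Introduction

We consider on $\mathbb T\times\mathbb R$ the system
$$
\partial_t\rho+\operatorname{div}(\rho U)=0,\qquad \rho(\partial_tU+U\cdot\nabla U)+\nabla P(\rho)=\mu\Delta U+(\nu-\mu)\nabla\operatorname{div}U .
$$
The pressure is smooth near $1$, and throughout
$$
P'(1)=1,\qquad \kappa:=\tfrac14\big(2+P''(1)\big)\ne0,\qquad 0<\mu\le\nu\le C_0\mu. \tag{1.1}
$$
The condition $\kappa\neq0$ is genuine nonlinearity. It holds for every polytropic or isothermal gas.

Write $\rho=1+n$, $U=(y,0)+v$ and $u=(n,v)$. Put $d=\operatorname{div}v$, $\omega=\partial_xv^2-\partial_yv^1$, $v^\perp=(-v^2,v^1)$ and $D=\partial_t+y\partial_x$. Let $h(0)=0$ and $h'(n)=P'(\rho)/\rho$. Then
$$
\begin{aligned}
&Dn+\operatorname{div}(\rho v)=0,\\
&Dv+v^2e_1+\nabla\big(h+\tfrac12|v|^2\big)+\omega v^\perp=\rho^{-1}(\nu\nabla d+\mu\nabla^\perp\omega).
\end{aligned}\tag{1.2}
$$
The average of $g$ in $x$ is $g_0=\mathbb P_0g$, and $g_{\ne}=g-g_0$.

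### 1.1. Background and known results

The threshold problem asks for which $\beta$ all Sobolev perturbations of size $\nu^\beta$ stay near the Couette flow. For 2-D incompressible fluids, $\beta=1/3$ suffices [14, 18].

For compressible fluids, Antonelli, Dolce and Marcati [2] showed that linear sound waves grow like $t^{1/2}$ until enhanced dissipation acts, at $t\sim\nu^{-1/3}$. Nonlinear stability on $\mathbb T\times\mathbb R$ was proved for $\beta>11/3$ by Huang, Li and Xu [9]. Li, Wang and Zhang [11] reached $\beta=1$ in $H^4$, and suggested on formal grounds that this is optimal. Qi and Yu [16] recently obtained $5/6$ on $\mathbb R^2$. In three dimensions the exponent $3/2$ is known [12].

The exponent $5/6$ is the natural limit of perturbative arguments. A sound wave of initial size $\nu^\beta$ has slope $\nu^\beta t^{3/2}$, so it breaks at $t\sim\nu^{-2\beta/5}$. For $\beta<5/6$ this precedes $\nu^{-1/3}$. The formal description of this steepening by Burgers' equation is known in the theory of discs [6, 8].

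### 1.2. Main results

**Theorem 1.1.** *Assume (1.1). Let $5/8<\beta\le5/6$, $\beta_0>2/3$ and $\sigma>0$. There are $S\in\mathbb N$ and $\nu_0,c>0$ with the following property. If $\nu\le\nu_0$ and*
$$
\|u_{in}\|_{H^S}\le\nu^\beta,\qquad \|\mathbb P_0(n_{in},v^2_{in})\|_{H^S}\le\nu^{\beta_0}, \tag{1.3}
$$
*then (1.2) has a unique global solution $u\in C([0,\infty);H^S)$. For all $t\ge0$,*
$$
\|(n,v^1_{\ne},v^2)\|_{L^\infty}\le\nu^{\frac45\beta-\sigma},\qquad 
\|\nabla u\|_{L^\infty}\le\nu^{\frac85\beta-1-\sigma},\qquad 
\|u_{\ne}\|_{L^2}\le\nu^{\beta-\sigma}\langle t\rangle^{\frac12}e^{-c\nu^{1/3}t}. \tag{1.4}
$$
*Moreover $\|(n,v^2,\nabla u)(t)\|_{L^\infty}\to0$ as $t\to\infty$.*

For $\beta>2/3$ the second condition in (1.3) follows from the first, with $\beta_0=\beta$. So the Sobolev threshold exponent is at most $2/3$. As in [11], the component $v_0^1$ may grow by lift-up, and only its derivative is controlled.

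**Theorem 1.2.** *Let $5/8<\beta<5/6$ and $\sigma>0$. Let $0\neq v_*\in C_c^\infty(\mathbb T\times\mathbb R)$ with $\mathbb P_0v_*=0$. For small $\nu$, the solution with $u_{in}=\nu^\beta(-\operatorname{curl}v_*,v_*)$ satisfies*
$$
\sup_t\|\nabla u(t)\|_{L^\infty}\ge\nu^{\frac85\beta-1+\sigma}.
$$

Letting $\beta\downarrow5/8$ shows that no bound $\|\nabla u\|_{L^\infty}\le\nu^{c}$ with $c>0$ holds for all mean-free data of size $\nu^{5/8}$, in any Sobolev space.

**Remark 1.3.** Unlike [11], we need $\kappa\ne0$ and a large Sobolev index. We do not reach the incompressible exponent $1/3$, and we do not claim that $2/3$ is sharp for the mean. Theorem 1.2 concerns the gradient only. It does not exclude a return to the Couette flow from larger data.

## 2. Reformulation of the system and main strategy

### 2.1. Good unknowns

The fields $\partial_x$ and $Z=\partial_y+t\partial_x$ commute with $D$. We separate the growing mean by setting
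$$
\tilde v=v-v_0^1e_1,\qquad V=y+v_0^1,\qquad D_V=\partial_t+V\partial_x,\qquad V'=1-\omega_0 .
$$
Let $\{f,g\}=\partial_xf\partial_yg-\partial_yf\partial_xg$ and $W=\omega+n$. Then
$$
DW+\operatorname{div}(Wv)=\mu\operatorname{div}(\rho^{-1}\nabla\omega)+\nu\{\rho^{-1},d\}, \tag{2.1}
$$
$$
Dd+\operatorname{div}(dv)+\Delta n=\operatorname{div}\big[\nabla(n-h)-2v^2e_1+\rho^{-1}(\nu\nabla d+\mu\nabla^\perp\omega)\big]+2\{v^1,v^2\}. \tag{2.2}
$$
The term $\mu\Delta n$ cancels in the equation for $W-\mu d$, the good unknown of [2, 11].

### 2.2. Parameters and notation

We choose $\delta$ small, then an integer $s$ large, then an even integer $S$ much larger, and finally $\nu_0$. With the absolute constant $C_1\ge2$ of Lemma 3.2, set
$$
\varepsilon=\delta^2,\quad t_0=\nu^{-\delta},\quad t_*=\nu^{-\frac25\beta+C_1\delta},\quad T=\nu^{-\frac13}|\log\nu|,\quad \Lambda_0=\nu^{-\frac{1+\varepsilon}2},\quad\Lambda=\nu^{-\frac12-\varepsilon}.
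$$
Since $5/8<\beta\le5/6$, we may assume
$$
\nu^{-1/4-\delta}\le t_*\le\nu^{-1/3}. \tag{2.3}
$$

We write $A\lessapprox B$ for $A\le\nu^{-C\varepsilon}B$ with $C$ absolute. This absorbs logarithms and constants depending on $s,S$. We write $A\ll B$ for $A\lessapprox\nu^{\delta/2}B$, and $o(\cdot)$ refers to $\nu\to0$. In Sections 4 and 5, constants in $\lesssim$ do not depend on $s,S$. A quantity is *negligible* if it is $O(\nu^N)$, with $N\to\infty$ as $s\to\infty$.

The frequency dual to $(x,y)$ is $\zeta=(k,\eta)$, and multipliers are identified with their symbols. The cutoff $\psi$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Finally, $\Pi$ is the orthogonal projection onto gradients.

### 2.3. Main strategy

- *A one-sided bound.* While the frequencies of $\partial_x$ and $Z$ stay below $t$, corrected Riemann invariants satisfy Burgers-type equations. A maximum principle, in the spirit of Oleinik [15], bounds their slopes from above by $C/t$ in a cone of directions.
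- *A dual energy.* We propagate that frequency localization in a negative norm, where compression has a good sign. This principle is due to Goodman [7] for viscous shocks and to Tadmor [17] for scalar laws. The shear, however, conserves the wave action, which is a different norm. We reconcile the two by averaging a family of dual energies, each carrying a weight modelled on Alinhac's ghost weight [1].
- *Large times.* At time $T$ the nonzero modes are negligible. The zero mode may still form shocks, and we control it with an entropy of high degree.

## 3. Frequency localization and the initial layer

The following bound is part of every bootstrap below. Here $c_0$ is a small constant.
$$
\|(n,\nabla u,\nu\nabla^2u)\|_\infty\le c_0,\qquad \|(n,\tilde v,\omega)\|_2\le1. \tag{3.1}
$$

**Lemma 3.1.** *Under (3.1),*
$$
\|\nabla^ju\|_2\lesssim\nu^{-j/2}\quad(1\le j\le S),\qquad \|\nabla^ju\|_\infty\lesssim\Lambda_0^{j-1}\quad(1\le j\le S/2+3).
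$$
*There is also a functional $\mathcal H\sim\|\langle\nabla/\Lambda_0\rangle^{S/2}\partial_xu\|_2^2$ with*
$$
\mathcal H'+\mathcal H\lesssim\|\partial_xu\|_2^2. \tag{3.2}
$$

*Proof.* Let $E_S=\int h'|\nabla^Sn|^2+\rho|\nabla^Sv|^2$. The Moser commutator estimates and (3.1) give
$$
E_S'+\mu\|\nabla^{S+1}v\|_2^2\lesssim E_S,
$$
$$
\tfrac d{dt}\langle\nabla^{S-1}v,\nabla^Sn\rangle+\tfrac12\|\nabla^Sn\|_2^2\lesssim\|\nabla^Sv\|_2^2+\nu^2\|\nabla^{S+1}v\|_2^2+\|\nabla^{S-1}u\|_2^2 .
$$
Add a large fixed multiple of the cross term to $E_S$. By interpolation, the sum $\tilde E$ is comparable to $E_S$ up to an additive constant. Also $C\|\nabla^Sv\|_2^2\le\frac\mu2\|\nabla^{S+1}v\|_2^2+C'\nu^{-S}$. Hence $\tilde E'+\tilde E\lesssim\nu^{-S}$, which gives the $L^2$ bounds. The $L^\infty$ bounds follow by interpolating between $\|\nabla u\|_\infty$ and $\|\nabla^Su\|_2$.

For (3.2), repeat the computation for $\partial_xu$ at the orders $J=S/2$ and $0$. The commutators are now bounded by
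$$
\sum_{j\ge1}\Lambda_0^{j-1}\|\nabla^{J+1-j}\partial_xu\|_2\lesssim\|\nabla^J\partial_xu\|_2+\Lambda_0^J\|\partial_xu\|_2 .\qquad\square
$$

In particular, the bound on $\nu\nabla^2u$ improves itself. The local solution continues as long as (3.1) holds, and frequencies $|\zeta|\ge\Lambda$ are negligible.

**Lemma 3.2.** *Let $u^{lin}$ solve the linearization of (1.2) at $u=0$, with the same data. For $t\le\nu^{-\sqrt\delta}$, (3.1) holds and*
$$
\|u\|_{H^5}+\sum_{|I|\le s}\|(\partial_x,Z)^Iu\|_2\lesssim\langle t\rangle^{C_1}\nu^\beta,\qquad \|u-u^{lin}\|_{H^5}\lesssim\langle t\rangle^{C_1}\nu^{2\beta}.
$$

*Proof.* We first show that the linear propagator from $t'$ to $t$ has $L^2$ norm at most $C\langle t\rangle^C$. For $k=0$, the norm of $(n,v^2)$ decreases and $v^1$ grows at most linearly.

For $k\ne0$, follow $\zeta(t)=(k,\eta-kt)$ and let $N(t)=\sup_{[t',t]}|\hat u|$. Integrating $\hat\omega'+\mu|\zeta|^2\hat\omega=-\hat n'$ by parts gives $|\hat\omega(t)|\le|\hat\omega(t')|+2N$. Since $|\hat u|'\le|\hat v^1|\le(2|k|N+|\hat\omega|)/|\zeta|$,
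$$
N'\le4|k||\zeta|^{-1}N+C\langle t\rangle N(t').
$$
The claim follows from $\int_{t'}^t|k|/|\zeta|\le2\log(2+t)$.

Let $\mathsf X$ denote the sum over $I$. Apply Moser's inequality in the coordinates $(x-ty,y)$, together with Lemma 3.1. The corresponding norm of the nonlinearity is at most $C\langle t\rangle^5\mathsf X(\Lambda\mathsf X+\nu)$. As $\Lambda\nu^\beta\le\nu^{1/9}$, Duhamel's formula closes the first estimate. A second application of Duhamel's formula gives the other. $\square$

## 4. Energy estimate under a one-sided bound

We work with a time scale $\tau$ and vector fields $Y,\Gamma$, in one of two settings.

- **(I)** $t\in[t_1,t_1+\tau]\cap[t_0,T]$, with $t_1\ge t_0$, $\tau=\min(t_1,\nu^{-1/3})$, $Y=(\tau/t_1)Z$ and $\Gamma=(\nu^{11\varepsilon}t_1)^{-1}(\partial_x,Z)$.
- **(II)** $t\ge T$, with $\tau=\nu^{-1/3-\varepsilon}$, $Y=\tau\partial_x$ and $\Gamma=\partial_x$.

In both, $\tau\ge\nu^{-\delta}$ and $\nu\tau^3\lessapprox1$. Also $Y=\iota\partial_y+\tau_1\partial_x$ with $0\le\iota\le1$ and $\tau\le\tau_1\le2\tau$. Put
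$$
g_\pm=\kappa\,\partial_y(v^2\pm n),\qquad G=|g_+|+|g_-|+\tau^{-1},\qquad \|\phi\|_G^2=\int G|\phi|^2+\nu|\nabla\phi|^2 .
$$
Assume (3.1), and suppose the following hold for a constant $A$ and some functions $R_\pm,\Phi_\pm$.

- **(H1)** $|\nabla^jY^i(n,\tilde v,\omega)|\ll\nu^{1/2}\Lambda^j\tau^i$ for $i+j\le6$.
- **(H2)** $|(n,\tilde v,R_\pm)|\le A\tau^{-2}$, $\ g_\pm\le A/\tau$, $\ G\le A\nu^\delta$, $\ |\partial_x(u,R_\pm)|\le AG/\tau$, $\ |\partial_yR_\pm-g_\pm|\le A/\tau$.
- **(H3)** $|(D_V\pm\partial_y)R_\pm-\nu\partial_y\Phi_\pm|\le A\tau^{-2}G$ and $\nu\tau^4|(\Phi_\pm,\nabla R_\pm)|^2\le AG$.
- **(H4)** $\|(e^{z\cdot\Gamma}u-u)\phi\|_2\ll\nu^{1/2}|z|\langle z\rangle\|\phi\|_G$ for all $z,\phi$.

The unknown $\dot u=(\dot n,\dot v)$ and the remainder size $\mathcal R$ are one of the following.

- **(a)** $\dot u=\psi(|\zeta|/\Lambda)\partial_xu$ and $\mathcal R=\nu^{\varepsilon S/5}\mathcal H^{1/2}$.
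- **(b)** In setting (I) only: $\dot u=\big(\psi(|\zeta|/\Lambda)(1-\psi(|\Gamma|))\Gamma^Iu\big)_{|I|=s}$ and $\mathcal R=1$.

We define $\dot d,\dot\omega,\dot W$ linearly from $\dot u$, and put $\dot v_s=(1-\Pi)\dot v$.

For a small constant $\epsilon_0$, a bar denotes the average over $\gamma\in(0,\gamma_0)$, where $\gamma_0=\epsilon_0\tau$. Define
$$
H=\langle\zeta\rangle^2+\gamma^2\langle k\rangle^2,\qquad m=\overline{H^{-1}}=\frac{\arctan(\gamma_0\langle k\rangle/\langle\zeta\rangle)}{\gamma_0\langle k\rangle\langle\zeta\rangle}\sim\frac1{\langle\zeta\rangle\,\mathsf l},\qquad \mathsf l=|\zeta|+\tau\langle k\rangle,
$$
$$
\langle Y\rangle=(\tau^2-Y^2)^{1/2},\qquad \|g\|_*=\|m^{1/2}g\|_2,\qquad \|g\|_\sharp=\tau^{1/2}\|\langle Y\rangle^{-1}g\|_2,
$$
$$
\mathfrak k=\mathbf 1_{k\ne0}\big(|k|^\varepsilon|\zeta|^{-1-\varepsilon}+\nu^{1/3}\langle\nu^{1/3}\zeta\rangle^{-2}\big),\qquad \mathsf d=\tau^{-1}+\mathfrak k+\nu|\zeta|^2 .
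$$
Note that $k^2|\zeta|^{-3}\le\mathfrak k\lesssim|\zeta|^{-1}$ and $\int\mathfrak k\,d\eta\lesssim1$. For $k\ne0$ we have $\mathsf d\gtrsim\nu^{1/3}$.

**Proposition 4.1.** *There is a functional $\mathcal E\sim\|(\dot n,\Pi\dot v)\|_*^2+\|\dot W\|_\sharp^2$ such that*
$$
\mathcal E'+c\big(\|\mathsf d^{1/2}(\dot n,\Pi\dot v)\|_*^2+\|\mathsf d^{1/2}\dot W\|_\sharp^2\big)\le C\tau^{-1}\mathcal E+\nu^{-C}\mathcal R^2 .
$$
*Also $\nu^C\|\dot u\|_2^2\le\mathcal E\le\nu^{-C}\|\dot u\|_2^2$. The constants are independent of $s$ and $S$.*

Thus the growth rate is $C/\tau$, although $\|\nabla u\|_\infty$ may be much larger.

### 4.1. The equation for $\dot u$

By (H1) and (H2), $|\nabla u|\lesssim G\sim C/\tau-2\kappa\partial_yv^2$. All entries of $\nabla u$ other than $\partial_yn$ and $\partial_yv^2$ are $O(1/\tau)$. Integration by parts gives
$$
\int G\phi^2\lesssim\tau^{-1}\|\phi\|_2^2+\tau^{-3}\|\partial_y\phi\|_2^2,\qquad \|e^{z\cdot\Gamma}\phi\|_G\lesssim\langle z\rangle\|\phi\|_G. \tag{4.1}
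$$
For the second bound, apply (H4) to $\int(e^{-z\cdot\Gamma}v^2-v^2)\phi\,\partial_y\phi$.

Write (1.2) as $Du+\mathcal F(u)=0$. Before the cutoff at $\Lambda$, the unknown in case (a) solves $D\dot u+\mathcal F'(u)\dot u=0$.

In case (b), put $u_{\le N}=\psi(|\Gamma|/N)u$ and $u_N=u_{\le N}-u_{\le N/2}$ for dyadic $N$. Apply $\Gamma^I$ to Meyer's telescoping formula (see [19]):
$$
\mathcal F(u)=\mathcal F(u_{\le4})+\sum_{N\ge8}\int_0^1\mathcal F'(u^{N,\theta})u_N\,d\theta,\qquad u^{N,\theta}=u_{\le N/2}+\theta u_N .
$$
Terms of bounded $\Gamma$-frequency are $O(\nu^{-C})$ in $H^4$. Apart from these, $D\dot u+\mathcal F'(u)\dot u$ is a sum of *difference terms*. They arise from the variable-coefficient terms of $\mathcal F'(u)\dot u$ by two replacements:

- $\dot u$ becomes $\varphi(\Gamma/N)\dot u$, with $\varphi\in C_c^\infty$;
- a coefficient $c(u)$ becomes $c_N=c(u^{N,\theta})-c(u)$, or $c_N=(\Gamma/N)^{I'}c(u^{N,\theta})$ with $I'\ne0$.

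When $c$ is a function of $u$ alone, $|c_N|$ is dominated by a rapidly decaying average in $z$ of $|e^{z\cdot\Gamma/N}u-u|$. Similarly $|\nabla c_N|$ is dominated by $G$ and an average of $e^{z\cdot\Gamma/N}G$. So (H4) and (4.1) give
$$
\|c_N\phi\|_2\ll\nu^{1/2}N^{-1}\|\phi\|_G,\qquad \|\phi\nabla c_N\|_2+\|\phi\nabla u\|_2\ll\|\phi\|_G. \tag{4.2}
$$

All positive-order moments of the kernel of $\psi(|\zeta|/\Lambda)$ vanish. Taylor's formula therefore yields
$$
\|[\psi(|\zeta|/\Lambda),c]g\|_2\le C_j\Lambda^{-j}\sum_{i=1}^j\|\nabla^ic\|_\infty\|\nabla^{j-i}g\|_2 .
$$
Take $j=S/2-8$ and use Lemma 3.1. In both cases the cutoff produces an error $O(\nu^{-C}\mathcal R)$ in $H^4$. Such errors give the last term in Proposition 4.1, and we omit them from now on. Only $O(|\log\nu|)$ values of $N$ remain.

We write $c\star\dot u$ for any sum of $O(|\log\nu|)$ products $c\,\dot u$ or $c\,\varphi(\Gamma/N)\dot u$, with coefficients bounded as in (H1). Either factor may carry a few derivatives $\nu^{1/2}\nabla$, each of which costs $\lessapprox1$.

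Following the effective-velocity idea of [4, 10], set
$$
f=(f^0,f')=\big(\dot n,\ \Pi\dot v+\tfrac\nu2\nabla\dot n\big).
$$
For a gradient $g$ we have $V\partial_xg+V'g^2e_1=\nabla(Vg^1)-V'g^\perp$. Also $\Pi(V\partial_x\dot v_s)=\Pi(V'\dot v_s^2e_1)$. Projecting the velocity equation gives $\partial_tf=\mathcal Af+F$, where
$$
\mathcal Af=-\big(\operatorname{div}(\rho f'+Uf^0),\ \nabla(U\cdot f'+h'f^0)\big)+\tfrac\nu2\Delta f,
$$
$$
F=\big(0,-2\Pi(\dot v_s^2e_1)\big)+\Pi\big(c\star(\dot u,\dot\omega)\big)+\nabla(c\,\dot v_s)+O(\nu^2\nabla^3f)+\sum_N\nabla\big(c_N\varphi(\Gamma/N)\dot u\big). \tag{4.3}
$$
In (4.3), $\Pi$ acts trivially on the scalar component, and $\nabla(\cdot)$ stands for a pair consisting of a divergence and a gradient.

### 4.2. The compressible part

Consider pairs $\chi=(\chi^0,\chi')$ in which $\chi'=(\chi^1,\chi^2)$ is a gradient. Put
$$
\pi=\operatorname{div}\chi',\qquad p=(p_1,p_2,\pi)=(\nabla\chi^0,\pi),\qquad p_\pm=p_2\pm\pi,\qquad q=\partial_x\chi,
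$$
$$
\mathsf e=\rho|\nabla\chi^0|^2+h'\pi^2,\qquad \mathsf e_\pm=\mathsf e\pm2\pi p_2,\qquad \tilde{\mathsf e}=\rho(q^0)^2+h'|q'|^2 .
$$
For a large constant $K$, define the quadratic form
$$
\mathcal Q[\chi]=\int(1+K\kappa n)(\mathsf e+\gamma^2\tilde{\mathsf e})+K\gamma^2(R_+\mathsf e_+-R_-\mathsf e_-)+\langle\gamma\rangle^2|\chi|^2 .
$$
It equals $(1+O(K\epsilon_0^2))\mathcal Q_0$, where $\mathcal Q_0[\chi]=\langle H\chi,\chi\rangle$. Let $\chi=\chi_\gamma$ solve $\mathcal Q[\chi,\cdot]=\langle f,\cdot\rangle$, and set
$$
E_\gamma=\mathcal Q[\chi],\qquad \mathcal G_\gamma=\int G(|p|^2+\gamma^2|q|^2)+\nu\mathcal Q_0[\nabla\chi],\qquad \mathcal S[\chi]=2\int p_1p_2-\gamma^2q^1q^2-\langle\gamma\rangle^2\chi^1\chi^2 .
$$

**Lemma 4.2.** *If $K$ is large and then $\epsilon_0$ is small,*
$$
E_\gamma'+c\,\mathcal G_\gamma\le\mathcal S[H^{-1}f]+C\tau^{-1}E_\gamma+2\langle F,\chi\rangle. \tag{4.4}
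$$
*Moreover $\nu\|H^{-1/2}\nabla f\|_2^2\lesssim\mathcal G_\gamma$ and $\|\mathsf l(\chi-H^{-1}f)\|_2^2\lesssim E_\gamma$.*

*Proof.* We have $E_\gamma'=2\langle F,\chi\rangle-\dot{\mathcal Q}$, where $\dot{\mathcal Q}=(\partial_t\mathcal Q)[\chi]-2\mathcal Q[\chi,\mathcal A^*\chi]$. This is the derivative of $\mathcal Q$ along the adjoint system
$$
\begin{aligned}
&D_V\chi^0+\tilde v\cdot\nabla\chi^0+h'\pi=-\tfrac\nu2\Delta\chi^0,\\
&D_V\chi'+\mathcal V\chi'+\Pi(\rho\nabla\chi^0+\tilde v\pi)=-\tfrac\nu2\Delta\chi'.
\end{aligned}
$$
Here we used, for gradients $g$,
$$
\Pi(Ve_1\operatorname{div}g)=V\partial_xg+\mathcal Vg,\qquad \mathcal Vg=(1-\Pi)(V'g^1e_2)-\Pi(V'g^2e_1). \tag{4.5}
$$

*Step 1: the main terms.* Leave aside viscosity and the terms containing $V'$ or $\mathcal V$. Then $D_V\pi+\operatorname{div}(\rho\nabla\chi^0+\tilde v\pi)=0$, and
$$
\begin{aligned}
&D_V\mathsf e+\operatorname{div}(\tilde v\mathsf e+2\rho h'\pi\nabla\chi^0)=-2\rho\nabla\tilde v:\nabla\chi^0\otimes\nabla\chi^0-P''(\rho)\,d\,\pi^2,\\
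&D_V\mathsf e_\pm\pm\partial_y(\mathsf e_\pm-2p_1^2)\pm2\partial_x(p_1p_\pm)=\operatorname{div}O(\tau^{-2}|p|^2)+O(G|p|^2),\\
&D_V\tilde{\mathsf e}+2\operatorname{div}(q^0q')=\operatorname{div}O(\tau^{-2}|q|^2)+O(G|q|^2+\tau^{-1}G|p||q|)+2h'q'\cdot\mathsf r,
\end{aligned}
$$
where $\mathsf r=\partial_x(1-\Pi)(n\nabla\chi^0+\tilde v\pi)$. The last two lines use $g\operatorname{div}g=\operatorname{div}(g\otimes g-\frac12|g|^2\mathrm{Id})$ for gradients $g$.

Since $D_Vn=-\partial_yv^2+O(1/\tau)$, the densities in $\mathcal Q$ make the following main contributions to $\dot{\mathcal Q}$:
$$
\begin{array}{ll}
\mathsf e:&-\partial_yv^2\,(2p_2^2+P''(1)\pi^2),\\
K\kappa n\,\mathsf e:&-\frac K2\sum_\pm g_\pm(p_\mp^2+p_1^2),\\
\pm K\gamma^2R_\pm\mathsf e_\pm:&-2K\gamma^2g_\pm p_1^2,\\
\gamma^2\tilde{\mathsf e}:&O(\gamma^2G|q|^2),\\
K\gamma^2\kappa n\,\tilde{\mathsf e}:&-\frac K2\gamma^2\sum_\pm g_\pm\big((q^0\mp q^2)^2+(q^1)^2\big).
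\end{array}
$$
The first line equals $\sum_\pm\big(-\frac12g_\pm p_\pm^2+O(|g_\pm||p||p_\mp|)\big)$. Recall that $-g_\pm\ge|g_\pm|-2A/\tau$ and $p_1=q^0$. For large $K$, the sum of the five lines is therefore at least
$$
(cG-C/\tau)(|p|^2+\gamma^2|q|^2).
$$

*Step 2: errors and viscosity.* Viscosity contributes $\nu\mathcal Q[\nabla\chi]$, plus terms in which a derivative falls on a weight. Integrate the term $\nu\partial_y\Phi_\pm$ from (H3) by parts. Up to $C\tau^{-1}E_\gamma+o(\mathcal G_\gamma)$, the local errors are bounded by
$$
CK\gamma^2\int\tau^{-2}G|p|^2+\tau^{-1}G|p||q|+\nu|(\Phi_\pm,\nabla R_\pm)||p||\nabla p|\ \le\ CK\epsilon_0\,\mathcal G_\gamma .
$$
The term $\langle\gamma\rangle^2|\chi|^2$ contributes $O(\langle\gamma\rangle^2\tau^{-2}\|\chi\|_2\|p\|_2)=O(E_\gamma/\tau)$.

Since $\mathsf r\perp q'$, the term with $\mathsf r$ carries a factor $O(|n|)$. It is at most
$$
C\tau^{-2}E_\gamma^{1/2}\big(\nu^{1/2}\|\gamma\partial_xp\|_2+\|p\|_2\big)\le C\tau^{-1}E_\gamma+o(\mathcal G_\gamma).
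$$

*Step 3: the shear.* We have $V'=1+O(1/\tau)$ and $\gamma^2\tau^{-2}\|p_1\|_2\|p\|_2\lesssim E_\gamma/\tau$. So the terms with $V'$ or $\mathcal V$ contribute $-\mathcal S[\chi]+O(E_\gamma/\tau)$ to $\dot{\mathcal Q}$.

The equation for $\chi$ gives $H^{-1}f-\chi=H^{-1}\nabla\mathsf b+\chi_1$, where
$$
\|\mathsf b\|_2\lesssim\gamma^2\tau^{-2}E_\gamma^{1/2},\qquad \mathcal Q_0[\chi_1]\lesssim\tau^{-4}E_\gamma .
$$
On our pairs, the symbol of $\mathcal S$ is at most $2H|k|/|\zeta|$. Hence
$$
|\mathcal S[H^{-1}\nabla\mathsf b,\phi]|\lesssim\|\mathsf b\|_2\|\partial_x\phi\|_2\le\gamma^{-1}\|\mathsf b\|_2\,\mathcal Q_0[\phi]^{1/2}.
$$
It follows that $\mathcal S[\chi]=\mathcal S[H^{-1}f]+O(E_\gamma/\tau)$, which proves (4.4).

The same decomposition and $\mathsf l\lesssim\tau\langle\gamma\rangle^{-1}H^{1/2}$ give the last assertion. For the bound on $\nabla f$, differentiate the equation for $\chi$ in space and use $\nu\gamma^4|\nabla R_\pm|^2\lesssim G$. $\square$

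We now average in $\gamma$. The quantity $\overline{\mathcal S[H^{-1}f]}$ is the derivative of $\|f\|_*^2$ along the *flat flow*, obtained by setting $u=0$ and $\nu=0$ in $\mathcal A$.

Write $\hat f'=i\zeta\,\mathcal U/|\zeta|$. Along $\eta'=-k$, the flat flow reads
$$
(\hat f^0)'=|\zeta|\,\mathcal U,\qquad \mathcal U'=-|\zeta|\hat f^0-k\eta|\zeta|^{-2}\mathcal U .
$$
As in [2], a cross term produces an almost conserved action:
$$
\mathcal I=|\zeta|^{-1}\Big(|\hat f|^2+\frac{k\eta}{|\zeta|^3}\operatorname{Re}(\hat f^0\bar{\mathcal U})\Big),\qquad |\mathcal I'|\lesssim\frac{k^2}{|\zeta|^3}\,\mathcal I. \tag{4.6}
$$
For a large constant $B$, define a multiplier of the type used in [3], but cut off at frequency $\tau$:
$$
1+\mathfrak g=\exp\Big(\frac B{|k|}\psi(|\zeta|/\tau)\int_{-\infty}^{\eta\operatorname{sgn}k}\mathfrak k\,d\eta'\Big)\quad(k\ne0),\qquad \mathfrak g=0\quad(k=0).
$$
Then $0\le\mathfrak g\lesssim|k|^{-1}\mathbf 1_{|\zeta|\le2\tau}$ and $k\partial_\eta\log(1+\mathfrak g)=B\mathfrak k+O(B/\tau)$. The formula for $m$ gives $k\partial_\eta\log(m|\zeta|)=O(\mathfrak k+1/\tau)$.

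Define a symmetric multiplier $\mathcal C$ and the energy $E^{com}$ by
$$
\langle\mathcal Cf,f\rangle=\sum_k\int(1+\mathfrak g)m|\zeta|\,\mathcal I\,d\eta-\|f\|_*^2,\qquad E^{com}=\overline{E_\gamma}+\langle\mathcal Cf,f\rangle\sim\|f\|_*^2 .
$$

**Lemma 4.3.** *With $C_2$ independent of $B$,*
$$
(E^{com})'+c\,\overline{\mathcal G_\gamma}+(B-C_2)\|((1+\mathfrak g)\mathfrak k)^{1/2}f\|_*^2\le C\tau^{-1}\|f\|_*^2+2\langle F,\bar\chi+\mathcal Cf\rangle. \tag{4.7}
$$

*Proof.* The flat flow produces the term with $B-C_2$. Diffusion has a good sign in $\langle\mathcal Cf,f\rangle$, except in the cross term, where it costs $O(\nu\Lambda)\|f\|_*^2$. It remains to pair $\mathcal Cf$ with the variable-coefficient part of $\mathcal Af$.

The coefficients $c=n,\tilde v,h'-1$ give terms $\langle f,c\phi\rangle$ with $\phi=\nabla\mathcal Cf$. From $|\mathcal C|\lesssim m(\mathfrak g+|k||\zeta|^{-2})$ and (4.1),
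$$
\|\mathsf l\phi\|_2\lesssim\tau\|f\|_*,\qquad \int G|\phi|^2\lesssim\tau^{-1}\|f\|_*^2. \tag{4.8}
$$
Since $\langle f,c\phi\rangle=\mathcal Q[\chi,\Pi(c\phi)]$ and $|\nabla c|+\gamma|\partial_xc|\lesssim G$, we get
$$
|\langle f,c\phi\rangle|\lesssim\mathcal G_\gamma^{1/2}\|G^{1/2}\phi\|_2+\tau^{-2}E_\gamma^{1/2}\|\mathsf l\phi\|_2 .
$$
Average in $\gamma$ and apply Young's inequality.

The coefficient $v_0^1$ gives $\langle[\mathcal C\partial_x,v_0^1]f,f\rangle$, and a term $\omega_0f^1e_2$ that we include in $F$. We use Calderón's commutator theorem (see [5, 19]): if $|\partial_\eta^j\mathsf a|\le C_j|\zeta|^{1-j}$ for all $j$, then $\|[\mathsf a,g(y)]\|_{L^2\to L^2}\lesssim\|g'\|_\infty$. By scaling, this is uniform in $k\neq0$.

Apply it to $|\zeta|$ and to $\tau k|\zeta|^2\mathcal C$. The commutator term is then at most
$$
C\|\omega_0\|_\infty\tau^{-1}\||\zeta|^{-1}f\|_2^2\lesssim\tau^{-1}\|f\|_*^2.\qquad\square
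$$

### 4.3. The incompressible part

We have $\mathsf l\sim|\zeta|+\langle Y\rangle$ and $\tau\le\langle Y\rangle\lesssim\tau\langle\zeta\rangle$. Hence $\|g\|_*\lesssim\|g\|_\sharp\le\|\langle Y\rangle^{-1/2}g\|_2$. By duality and interpolation, multiplication by $c$ has norm $\lesssim\|c\|_\infty+\tau^{-1}\|Yc\|_\infty$ in the last two norms.

The equation for $\dot W$ contains $\operatorname{div}(W\dot v)$ and its difference terms. Denote their sum by $\operatorname{div}(W\star\dot v)$. We remove it using the displacement $\xi=\nabla\Delta^{-1}\dot n$:
$$
\widetilde W=\dot W-\mu\dot d-\operatorname{div}(W\star\xi),\qquad w=(\tau+Y)^{-1}\widetilde W .
$$
The total dissipation is
$$
\mathcal N^2=\overline{\mathcal G_\gamma}+\|\mathsf d^{1/2}f\|_*^2+\tau\|\mathsf d^{1/2}w\|_2^2+\tau\|w\|_G^2 .
$$

On the spectrum of $\dot u$ we have $1\le|\zeta|\le2\Lambda$, and either $k\ne0$ or $|\eta|\ge\nu^{11\varepsilon}\tau$. There,
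$$
|\zeta|^{-1}\lessapprox\mathsf d,\qquad |\zeta|\le(\tau/\nu)^{1/2}\mathsf d\lessapprox(\nu\tau)^{-1}\mathsf d,\qquad \langle Y\rangle^{-1}\lesssim m(|\zeta|+|\zeta|^2/\tau).
$$
These inequalities give $\|\xi\|_\sharp+(\nu\tau)^{1/2}\|f\|_\sharp\lessapprox\|\mathsf d^{1/2}f\|_*$, and then
$$
\|(1+\mathsf d)^{1/2}(\dot W-\widetilde W)\|_\sharp\ll\|\mathsf d^{1/2}f\|_*\lessapprox\|f\|_*. \tag{4.9}
$$
Comparing symbols once more,
$$
\begin{gathered}
\|\langle Y\rangle^{-1/2}(\dot u,\dot\omega)\|_2\lessapprox(\nu\tau)^{-1/2}\mathcal N,\qquad \|(\xi,\dot v_s)\|_\sharp\lessapprox\mathcal N,\\
\|\dot v_s\|_2\lesssim\tau\mathcal N,\qquad \|\dot u\|_2\lesssim(\tau/\nu)^{1/2}\mathcal N .
\end{gathered}\tag{4.10}
$$

Let $\mathsf S=D\widetilde W+\operatorname{div}(v\widetilde W)-\mu\Delta\widetilde W+\operatorname{div}(wYv)$. Then
$$
Dw+\operatorname{div}(vw)-\mu\Delta w=(\tau+Y)^{-1}\mathsf S .
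$$
Set $\Psi=\rho^{-1-\kappa}w+\mathfrak gw$ and $E^{in}=\tau\langle w,\Psi\rangle$. The power of $\rho$ is chosen so that transport contributes $\tau\int\kappa d\,\rho^{-1-\kappa}w^2$, where $\kappa d\le C/\tau-G/2$.

In the part with $\mathfrak g$, we have $|\langle\tilde vw,\nabla\mathfrak gw\rangle|\lesssim\tau^{-1}\|w\|_2^2$. The commutator theorem handles $v_0^1$. Thus
$$
(E^{in})'+c\tau\|w\|_G^2+B\tau\|((1+\mathfrak g)\mathfrak k)^{1/2}w\|_2^2\le C\tau^{-1}E^{in}+2\tau\langle(\tau+Y)^{-1}\mathsf S,\Psi\rangle. \tag{4.11}
$$

**Lemma 4.4.** *The last term in (4.11) is $\ll\mathcal N^2$.*

*Proof.* By (4.1), $\tau^{1/2}\|\Psi\|_G\lesssim\mathcal N$. So a term $\operatorname{div}\mathsf F$ in $\mathsf S$ is acceptable if $\|\mathsf F\|_\sharp\ll\nu^{1/2}\mathcal N$. We go through the terms arising from (2.1) and (2.2).

*Transport.* Letting $z\to0$ in (H4) gives $\|wYv\|_\sharp\ll(\nu\tau)^{1/2}\|w\|_G$. Next, $\varphi(\Gamma/N)\widetilde W=\tau N\tilde\varphi(\Gamma/N)w$ with $\tilde\varphi$ bounded in $C_c^\infty$. Hence $\mathsf F=c_N\varphi(\Gamma/N)\dot W$ is acceptable by (4.1), (4.2) and (4.9).

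*The correction $\mu\dot d$.* It cancels $\mu\Delta\dot n$. The remaining terms from (2.2), the term $\mu^2\Delta\dot d$, and the nonlinear part of $\mu\operatorname{div}(\rho^{-1}\nabla\omega)$ all satisfy
$$
\|\mathsf F\|_\sharp\lessapprox\nu\|(\dot u,\dot\omega)\|_\sharp\lessapprox(\nu/\tau)^{1/2}\mathcal N .
$$

*The correction $\operatorname{div}\mathsf X$, with $\mathsf X=W\star\xi$.* By (4.5),
$$
D_V\xi+\dot v=\dot v_s-\mathcal V\xi+\Pi(c\star\dot u),
$$
whose $\sharp$-norm is $\lessapprox\mathcal N$. The same holds with $\varphi(\Gamma/N)$ applied to $\xi$ and $\dot v$, since the commutator involves only differences of $v^1_0$. By (2.1), $D_VW$ acts as a multiplier of norm $\ll\nu^{1/2}$.

Now $D_V\operatorname{div}\mathsf X=\operatorname{div}(D_V\mathsf X-V'\mathsf X^2e_1)$, so $\operatorname{div}(W\star\dot v)$ cancels. The remaining fluxes are $D_V\mathsf X+W\star\dot v$, $V'\mathsf X^2e_1$, $\tilde v\operatorname{div}\mathsf X$ and $\mu\nabla\operatorname{div}\mathsf X$. All are acceptable by (H1) and (4.10).

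*The bracket in (2.1).* It produces terms $\nu\{\mathsf a,\mathsf b\}$, where $(\mathsf a,\mathsf b)$ is $(c,\varphi\dot d)$ or $((1+c')\varphi\dot n,\operatorname{div}c)$. Here $\varphi$ is $1$ or $\varphi(\Gamma/N)$, and $c$ obeys the second bound in (4.2). Use
$$
\tau_1\{\mathsf a,\mathsf b\}=\partial_y(\mathsf bY\mathsf a)-Y(\mathsf b\,\partial_y\mathsf a).
$$
The first flux is acceptable, by (4.10) and $\|Yg\|_\sharp\le\tau^{1/2}\|g\|_2$. For the second, write $Y(\tau+Y)^{-1}=1-\tau(\tau+Y)^{-1}$. Its contribution is
$$
\lessapprox\nu\Lambda\|\dot u\|_2\|\Psi\nabla c\|_2+\nu^{(1+\delta)/2}\|\dot u\|_\sharp\,\tau^{1/2}\|\Psi\|_2\ll\mathcal N^2.\qquad\square
$$

### 4.4. Proof of Proposition 4.1

It remains to estimate $\langle F,\bar\chi+\mathcal Cf\rangle$ in (4.7).

By (4.10), the three middle terms of (4.3) have $*$-norm $\ll\tau^{-1/2}\mathcal N$. They contribute $\ll\mathcal N^2$.

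In the last sum of (4.3), integrate by parts, so that $c_N$ multiplies $p$ or $\nabla\mathcal Cf$. By (4.8), $\overline{\|p\|_G^2}+\|\nabla\mathcal Cf\|_G^2\lesssim\mathcal N^2$. Moreover
$$
\|\varphi(\Gamma/N)\dot u\|_2\lessapprox(\tau N)^{1/2}\|\langle Y\rangle^{-1/2}\dot u\|_2\lessapprox(N/\nu)^{1/2}\mathcal N .
$$
By (4.2), this sum also contributes $\ll\mathcal N^2$.

The first term of (4.3) has Fourier transform bounded by $2k^2|\zeta|^{-3}|\hat{\dot\omega}|$. Lemma 4.2 gives $\|\mathsf l(\bar\chi-mf)\|_2\lesssim\|f\|_*$, and we have $\mathsf l^{-1}k^2|\zeta|^{-3}\lesssim(m\mathfrak k/\tau)^{1/2}$. So this term contributes at most
$$
C_3\|((1+\mathfrak g)\mathfrak k)^{1/2}(f,\dot W)\|_*^2+C\tau^{-1}\|f\|_*^2,
$$
with $C_3$ independent of $B$.

Take $B$ large, set $\mathcal E=E^{com}+E^{in}$, and add (4.7) and (4.11). By (4.9),
$$
\mathcal E'+c\,\mathcal N^2\le C\tau^{-1}\mathcal E+\nu^{-C}\mathcal R^2,
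$$
and the proposition follows. $\square$

## 5. Pointwise estimates up to time $T$

Let $\alpha=\frac52+\delta$, $\Theta=(t/t_*)^\alpha$ and $\lambda=\nu^{10\varepsilon}t$. Define
$$
M=\frac{\alpha\Theta}{t^2(1+\Theta)},\qquad M^*=\max_{t'\le t}M(t'),\qquad M_2=\frac{\alpha\Theta}{t^2},\qquad a=(1+\Theta)^{-3/\alpha}.
$$
Let $b=tM$ for $\Theta\le\frac12$, and $b=\nu^{-1}t^{-4}+t^{-1}$ afterwards. On $[t_0,T]$, using (2.3),
$$
\begin{gathered}
M'=\frac{\alpha-2}tM-tM^2,\qquad \frac{a'}a=-\frac3\alpha tM,\qquad t^2M\le3,\qquad ta\ge1,\\
M^*\lesssim\min(t_*^{-2},t^{1/2}M,M/a),\qquad tM\lesssim b\lesssim\nu^\delta t^2M,\qquad \nu b\lesssim|\log\nu|^3M/t^2 .
\end{gathered}\tag{5.1}
$$

Let $\partial_y^{-1}$ be the multiplier $(i\eta)^{-1}\mathbf 1_{k\ne0}\,\psi(4|Z|/t)$, and let $\mathcal K=\partial_x\partial_y^{-1}$. Expanding $(Z-t\partial_x)^{-1}$ in a geometric series shows that $t\mathcal K$ is bounded on every $L^p$. It also gives $\|\partial_y^{-1}g\|_\infty\lesssim t^{-1}\|g\|_{L^\infty_yL^1_x}$.

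Let $\mathsf c=\sqrt{P'(\rho)}$, and let $r_\pm=v^2\pm\int_1^\rho\mathsf c\,d\rho/\rho$ be the Riemann invariants. Their corrected versions are
$$
R_\pm=\kappa\big(r_\pm+\mathcal M_\pm r_\mp-\mathcal K\partial_y^{-1}W\big),\qquad \mathcal M_\pm=\tfrac14\big(\mathcal K^2\mp\mathcal K\partial_y^{-1}\mp\nu\partial_y\big).
$$
Finally, put $X_\varsigma=-\partial_x+\varsigma aZ$ for $\varsigma\in\{0,\pm1\}$.

**Proposition 5.1.** *There are $A_0,A_1$, independent of $s$, such that on $[t_0,T]$ the bound (3.1) holds and*
$$
|(n,v^2)|\le A_0M,\quad|\partial_y(n,v^2)|\le A_1b,\quad|W|\le M^*,\quad\|(n,v^2,W)\|_2\le M_2, \tag{5.2}
$$
$$
X_\varsigma R_\pm\le2M, \tag{5.3}
$$
$$
\|(\partial_x,Z)^Iu\|_2\le\nu^{-\varepsilon s/2}(\nu^{11\varepsilon}t)^s\qquad(|I|=s). \tag{5.4}
$$

Since $M(t_0)\gtrsim\nu^{\beta-2C_1\delta}$, Lemma 3.2 gives these bounds at $t_0$ with a factor $o(1)$. We assume them up to some time and improve them.

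By (5.4), Moser's inequality and Lemma 3.1, smooth functions of $u$ are negligible at frequencies $|(\partial_x,Z)|\ge\lambda$ or $|\zeta|\ge\Lambda$. We omit negligible terms. Then, in any $L^p$ with $p\geq 2$,

- $Z$ costs $\lambda$;
- $\partial_y$ costs $\Lambda$;
- $\partial_x=(Z-\partial_y)/t$ costs $\min(\lambda,\Lambda/t)$.

From $v^1_{\ne}=\mathcal Kv^2-\partial_y^{-1}\omega$ and (5.1),
$$
\begin{gathered}
|v_{\ne}^1|\lesssim M^*/t,\qquad |\partial_xv^1|\lesssim M,\qquad |\nabla u|+t|\partial_x(n,v^2)|\lesssim b,\\
|R_\pm-\kappa(v^2\pm n)|\lesssim|\log\nu|^3M^*/t^2,\qquad \partial_yR_\pm=g_\pm+o(\min(b,1/t)).
\end{gathered}\tag{5.5}
$$
Also $\|v^1_{\neq}\|_2\lesssim M_2=o(1)$. This improves (3.1).

Next, (5.3) says that $a|ZR_\pm|\le2M+\partial_xR_\pm$. Hence
$$
\|Z(R_\pm,n,v^2)\|_{L^\infty_yL^1_x}\lesssim M/a,\qquad |Z(R_\pm,n,v^2)|\lesssim b/(ta). \tag{5.6}
$$

### 5.1. The zero mode

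Put $\mathsf z=\nu^{-C_1\delta}\big(\|\mathbb P_0(n_{in},v_{in}^2)\|_{H^S}+\nu^{2\beta}\big)$. Since $\beta_0>2/3$, we have $\mathsf z=o(M)$ on $[t_0,T]$.

**Lemma 5.2.** *We have*
$$
|\mathbb P_0(n,v^2)|\lesssim\mathsf z+|\log\nu|\frac{M^*}{t_*}=o(\nu^{\frac23+3\delta}),\qquad \|\mathbb P_0(n,v^2)\|_2\le\nu^{\frac{13}{24}}, \tag{5.7}
$$
$$
|\mathbb P_0R_\pm|+a|\partial_y\mathbb P_0R_\pm|=o(M),\qquad |v_0^1|\le\min(1/t,\,t/\Lambda). \tag{5.8}
$$

*Proof.* The functions $z_\pm=\mathbb P_0(\rho v^2\pm n)$ solve
$$
(\partial_t\pm\partial_y)z_\pm=-\mathbb P_0Z\big(\rho(v^2)^2+P(\rho)-n\big)+\nu\partial_y^2v_0^2 .
$$
Gronwall's inequality absorbs the viscous term, because $\nu\lambda^2T=o(1)$.

By (5.6), the first term on the right is $O(M^2/a)$, and $\int_{t_0}^tM^2/a\lesssim|\log\nu|M^*/t_*$. This gives the first bound. For $\partial_yz_\pm$ the forcing is multiplied by $\lambda$, and $a\lambda|\log\nu|M^*/t_*=o(M)$. Since $\mathbb P_0R_\pm-\kappa z_\pm=O(M^2+\nu b)$, the first part of (5.8) follows.

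In $L^2$, the forcing is $O(M_2a^{-1}(Mb/t)^{1/2})$ by (5.6). Its integral is $\lessapprox t_*^{-3}+\nu^{-\delta-1/2}t_*^{-11/2}T$, which is $\ll\nu^{13/24}$.

Finally, $\partial_tv_0^1=-v_0^2+\mathbb P_0(v^2\omega)+O(\nu\Lambda M^*+\nu\lambda b)=O(\nu^{2/3+3\delta})$. Integrating gives the last bound. $\square$

### 5.2. The Burgers equations

Let $\mathcal J=1+t\mathcal K=\mathbb P_0+Z\partial_y^{-1}$, so that $\partial_y\mathcal J=Z$. Define
$$
L_\pm=D+v\cdot\nabla\pm\mathsf c\,\partial_y\mp\frac{\partial_x}{2t}\mp\frac Z{2t^2},\qquad \mathcal L_\pm=L_\pm-\frac\nu2\partial_y^2 .
$$

**Lemma 5.3.** *We have*
$$
\mathcal L_\pm R_\pm=\frac{R_\pm}{2t}-\frac1{2t}\Big(1\pm\frac Zt\Big)\mathcal JR_\pm+F_\pm, \tag{5.9}
$$
*where $|F_\pm|\lesssim\nu^{-3\varepsilon}M/t^2$ and $\|F_\pm\|_2\lessapprox(t^{-2}+\nu^{1/2})M_2$.*

*Proof.* Write $\equiv$ for equality up to $O(\nu^{-3\varepsilon}M/t^2)$. We start from the exact identity
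$$
(D+v\cdot\nabla\pm\mathsf c\,\partial_y)r_\pm=\mp\mathsf c\,\partial_xv^1+\rho^{-1}\big(\nu\Delta v^2-(\nu-\mu)\partial_x\omega\big).
$$
By (5.1),
$$
\nu\Lambda^2(M^2+\nu b)\equiv0,\qquad \nu\partial_x^2v^2\equiv0,\qquad \nu\partial_x(\omega,W)=O(\nu\Lambda M^*/t)\equiv0 .
$$
Insert $\partial_xv^1=\mathcal K(\partial_xv^2+n-W)$. The right side becomes $\equiv\mathcal A_\pm r_\pm+\mathcal B_\pm r_\mp\pm\mathcal KW$, where
$$
\mathcal A_\pm=\tfrac12(\mp\mathcal K\partial_x-\mathcal K+\nu\partial_y^2),\qquad \mathcal B_\pm=\mathcal A_\pm+\mathcal K=\mp2\partial_y\mathcal M_\pm .
$$
In particular, $(D\pm\partial_y)r_\pm=O(\nu^{-2\varepsilon}M)$ and $\nu\partial_y(D\pm\partial_y)r_\pm\equiv0$. Since $[D,\partial_y^{-1}]=\mathcal K\partial_y^{-1}$, it follows that
$$
(D\pm\partial_y)\mathcal M_\pm r_\mp\equiv-\mathcal B_\pm r_\mp .
$$
Moreover $|\mathcal M_\pm r_\mp|\lesssim M/t^2+\nu b$. The operators $v\cdot\nabla$, $(\mathsf c-1)\partial_y$ and $\mathcal A_\pm$ cost at most $\nu^{-2\varepsilon}$, by (5.8). So they send this correction to $\equiv0$.

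The same is true for $\mathcal K\partial_y^{-1}W$, whose $x$- and $y$-derivatives are $O(M^*/t^2)$ and $O(M^*/t)$. Since (2.1) is in divergence form,
$$
|\mathcal K\partial_y^{-1}DW|\lesssim t^{-1}(MM^*+\nu\Lambda M^*+\nu\Lambda^2M^2)+t^{-2}|v_0^1|M^*\equiv0 .
$$
Hence $(D\pm\partial_y)\mathcal K\partial_y^{-1}W\equiv\pm\mathcal KW$. Altogether,
$$
(D+v\cdot\nabla\pm\mathsf c\,\partial_y-\mathcal A_\pm)R_\pm\equiv0 .
$$
To obtain (5.9), substitute $t\mathcal K=\mathcal J-1$ and $\mathcal K\partial_x=-\partial_x/t+Z(\mathcal J-1)/t^2$.

For the $L^2$ bound, take the same terms with one factor in $L^2$. Use that $\mathcal M_\pm$ costs $\lessapprox t^{-2}+\nu^{1/2}$. $\square$

Two consequences will be used below. First, (5.9) gives
$$
(D\pm\partial_y)R_\pm=O(\nu^{-2\varepsilon}M),\qquad \mathbb P_0(D\pm\partial_y)R_\pm=o(M). \tag{5.10}
$$
Second, with $\kappa'=(1-\kappa)/\kappa$,
$$
v^2\pm\mathsf c=\pm1+R_\pm+\kappa'R_\mp+Q_\pm,\qquad X_\varsigma Q_\pm=o(M),\quad \partial_yQ_\pm=o(1/t). \tag{5.11}
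$$

### 5.3. The maximum principle

Fix a sign, and write $R=R_\pm$, $L=L_\pm$, $\mathcal L=\mathcal L_\pm$. To remove the opposite wave, we tilt $X_\varsigma$:
$$
\theta=\pm\tfrac{\kappa'}2(-\mathcal K+\varsigma a\mathcal J)R_\mp,\qquad \tilde X=X_\varsigma+\theta\partial_y,\qquad \mathsf Y_\varsigma=\tilde XR .
$$
On nonzero modes, $-\mathcal K+\varsigma a\mathcal J$ costs $\lambda/t=\nu^{10\varepsilon}$. So (5.8) and (5.10) give
$$
\theta=o(M),\qquad \partial_y\theta=\pm\tfrac{\kappa'}2X_\varsigma R_\mp=O(b/t),\qquad L\theta=\kappa'X_\varsigma R_\mp+o(M).
$$
In particular $\mathsf Y_\varsigma=X_\varsigma R+o(M)$. The commutator is
$$
[L,\tilde X]=\varsigma a'Z+\big(L\theta-\tilde X(v^2\pm\mathsf c)\big)\partial_y-(\theta+\tilde Xv^1)\partial_x .
$$
By (5.11), the coefficient of $\partial_y$ is $-\mathsf Y_\varsigma+o(M)$. The last term contributes $O(Mb/t)$, and the viscous commutator contributes $O(\nu\Lambda^2Mb/t)$. Both are $o(M/t)$, as is $\tilde XF_\pm$.

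Finally $\tilde X\mathcal JR=o(M)$. Indeed $\partial_x\mathcal JR=Z\mathcal KR$, and by (5.6) and (5.8),
$$
aZ\mathcal JR=a\partial_y\mathbb P_0R+aZ\partial_y^{-1}ZR=o(M)+O(\lambda M/t).
$$
Since $\partial_yR=t\mathsf Y_0+o(tM)$, we have proved
$$
\mathcal L\mathsf Y_\varsigma=\frac{\mathsf Y_\varsigma}{2t}-t\big(\mathsf Y_\varsigma+o(M)\big)\big(\mathsf Y_0+o(M)\big)-\frac3\alpha tM(\mathsf Y_\varsigma-\mathsf Y_0)+o(M/t). \tag{5.12}
$$

**Upper bound.** Suppose some $\mathsf Y_\varsigma$ reaches $M$ for the first time. At that point $\mathsf Y_0\le M$, and $\mathcal L\mathsf Y_\varsigma\ge M'$. But (5.12) gives
$$
\mathcal L\mathsf Y_\varsigma\le\frac M{2t}-tM^2-\Big(\frac3\alpha-1-o(1)\Big)tM(M-\mathsf Y_0)+o(M/t)<M',
$$
because $\frac52<\alpha<3$. So $\mathsf Y_\varsigma<M$, which improves (5.3).

By periodicity, $-\partial_xR\le2M$ implies $|R_{\ne}|\le4\pi M$. With (5.8), this improves the first bound of (5.2) for $A_0=A_0(\kappa)$.

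**Lower bound.** For $\Theta\le\frac12$, use the barrier $M_1=\alpha\Theta t^{-2}(1-\Theta)^{-1}\le3M$. It solves $M_1'=\frac{\alpha-2}tM_1+tM_1^2$. The same argument gives $-\mathsf Y_0<M_1$.

For $\Theta\ge\frac12$, let $\mathsf H=-\mathsf Y_0+4R^2/(\nu t)$. Since $\mathcal L(R^2)=2R\mathcal LR-\nu(\partial_yR)^2$, equations (5.9) and (5.12) give
$$
\mathcal L\mathsf H\le-2t\mathsf Y_0^2+Cb/t^2,\qquad 4R^2/(\nu t)\le Cb/t,
$$
with $C=C(A_0)$. If $\mathsf H=A'b/t$ with $A'$ large, then $|\mathsf Y_0|\ge A'b/(2t)$. As $b\ge1/t$, this gives $\mathcal L\mathsf H<-5A'b/t^2\le(A'b/t)'$. So $\mathsf H<A'b/t$, which improves the second bound of (5.2) for $A_1$ large.

### 5.4. The bounds on $W$ and in $L^2$

Let $\Omega=(W-\mu d)/\rho$. By (2.1) and (2.2), for $p=2,\infty$,
$$
\|(D+v\cdot\nabla-\mu\Delta)\Omega\|_p\lessapprox\nu^{1/2}\|(n,\tilde v,\omega)\|_p .
$$
For the bracket, use $\{\rho^{-1},d\}=\partial_x\rho^{-1}Zd-Z\rho^{-1}\partial_xd$. For every other term, count derivatives and use $\Lambda M^*\le1$.

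Now $\nu^{1/2}T\ll1$. The maximum principle and the estimate for $\int\rho\Omega^2$ give $|W|=o(M^*)$ and $\|W\|_2=o(M_2)$.

For $p=2,4$, multiply (5.9) by $p\,\mathsf wR^{p-1}$, where $\mathsf w=1\mp\frac{\kappa'}2R_\mp$. By (5.10) and (5.11), $L\mathsf w$ cancels the term $\kappa'\partial_yR_\mp$ in the divergence of $L$. Also $\int R^p\partial_yR=0$. Thus
$$
\frac d{dt}\int\mathsf wR^p=\frac{p+o(1)}{2t}\int R^p-\frac{\nu p(p-1)}2\int\mathsf wR^{p-2}(\partial_yR)^2+p\int\mathsf wR^{p-1}\Big(F_\pm-\frac{\mathbb P_0R}{2t}\Big). \tag{5.13}
$$
Take $p=2$. We have $\int R\,\mathbb P_0R\ge0$ and $\|F_\pm\|_2=o(M_2/t)$, while $M_2^2$ is proportional to $t^{1+2\delta}$. Hence $\|R\|_2=o(M_2)$, and all of (5.2) is improved.

### 5.5. Tangential regularity

We verify (H1)–(H4) in setting (I). Hypotheses (H1) and (H2) follow from (2.3) and (5.2)–(5.5), since $\partial_yR=ZR-t\partial_xR\le3tM$. Hypothesis (H3), with $\Phi_\pm=\frac12\partial_yR_\pm$, follows from (5.9) and $\nu\tau^4G\lesssim1$.

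For (H4), consider $\mathsf P=4M(ty-x)-R$ on $\mathbb R^2$. By (5.3),
$$
tM\le\partial_y\mathsf P\lesssim\min(G,b),\qquad |\Gamma\mathsf P|\le\ell\,\partial_y\mathsf P,\qquad \ell=\frac3{ta\,\nu^{11\varepsilon}t_1}.
$$
So $\mathsf P$ is nondecreasing along $\ell|z|\partial_y\pm z\cdot\Gamma$. It follows that
$$
|e^{z\cdot\Gamma}R-R|(x,y)\lesssim\int_{|y'|\le\ell|z|}\partial_y\mathsf P(x,y+y')\,dy' .
$$
By Cauchy–Schwarz and a translation of $\phi$,
$$
\|(e^{z\cdot\Gamma}R-R)\phi\|_2^2\lesssim\ell^2b|z|^2\Big(\int G\phi^2+\ell^2b|z|^2\|\partial_y\phi\|_2^2\Big).
$$
For $\Theta\ge\frac12$ we have $\ell^2b\lessapprox\nu^{-1}t_*^{-8}\le\nu^{1+8\delta}$. This gives (H4) for $R$.

For $\Theta\le\frac12$ we have $|\Gamma R|\lessapprox M^*/t$. The same bound holds at all times for $\Gamma v^1$ and $\Gamma(R_\pm-\kappa(v^2\pm n))$. This suffices, because $M^*/t\ll(\nu/\tau)^{1/2}\le(\nu G)^{1/2}$.

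Cover $[t_0,T]$ by $O(|\log\nu|)$ consecutive intervals of type (I), and apply Proposition 4.1(b). On each interval, and at each junction, $\mathcal E+\nu^{-C}$ grows by a factor independent of $s$. At a junction this uses that the multiplier defining $\dot u$ decreases in modulus.

Hence $\|\Gamma^Iu\|_2\le\nu^{-C_*}$ with $C_*$ independent of $s$. Choosing $\varepsilon s>4C_*$ improves (5.4). Proposition 5.1 is proved. $\square$

**Corollary 5.4.** *$\mathcal H(T)$ is negligible.*

*Proof.* Up to a negligible part, $\partial_xu$ has frequencies $|\zeta|\ge t/2$. So Proposition 4.1(a) gives $\mathcal E'\le(C/\tau-c\nu t^2)\mathcal E$, up to a negligible term. Since $\nu T^3=|\log\nu|^3$, the norm $\|\partial_xu(T)\|_2$ is negligible. Interpolate with Lemma 3.1. $\square$

## 6. Estimates for large times

Set $\bar a=\nu^{2/3+2\delta}$, $\bar b=\nu^{1/3+\delta}$ and $E_0=\nu^{13/24}$.

**Proposition 6.1.** *For some $c_1>0$ and all $t\ge T$,*
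$$
\begin{gathered}
|\mathbb P_0(n,v^2)|\le\bar a,\qquad |\partial_y\mathbb P_0(n,v^2)|\le\bar b,\qquad |W_0|\le\nu^{1/2+\delta},\\
\|\mathbb P_0(n,v^2,W)\|_2\le\nu^{1/4},\qquad \mathcal H\le\nu^{100}e^{-c_1\nu^{1/3}(t-T)} .
\end{gathered}\tag{6.1}
$$

*Proof.* By Section 5, these bounds hold at $T$ with a factor $o(1)$. We assume them and improve them. They improve (3.1).

*Step 1: nonzero modes.* Hypotheses (H1)–(H4) hold in setting (II), with $R_\pm=\kappa(v^2\pm n)$ and $\Phi_\pm=\kappa d/\rho$. Indeed $\bar a\le\tau^{-2}$, $\bar b\le\tau^{-1}$ and $\nu\tau^4\bar b\le1$.

As $1/\tau=o(\nu^{1/3})$, Proposition 4.1(a) and (3.2) give
$$
\mathcal E'+c\nu^{1/3}\mathcal E\le\nu^{2\varepsilon S/5-C}\mathcal H,\qquad \mathcal H'+\tfrac12\mathcal H\le\nu^{-C}\mathcal E .
$$
So $\mathcal E+\nu^{C+1}\mathcal H$ decays at the rate $c\nu^{1/3}/2$. With Corollary 5.4, this improves the bound on $\mathcal H$.

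*Step 2: energy of the zero mode.* In the rest of the proof, $(n,v,W)$ stands for $\mathbb P_0(n,v^2,W)$. We have
$$
n_t+(\rho v)_y=0,\qquad v_t+vv_y+h_y=\nu\rho^{-1}v_{yy},
$$
up to forces that are $O(\nu^{20})$ in $(L^1_t\cap L^\infty_t)H^5$. They affect none of the estimates below, and we omit them.

Use the physical energy, and the same energy with $v$ replaced by $\bar v=v+\nu\rho^{-2}n_y$, which solves $\bar v_t+v\bar v_y+h_y=0$. Use also
$$
\frac d{dt}\int(\rho v_y^2+h'n_y^2)+\nu\|v_{yy}\|_2^2\lesssim\bar b\,\|(n,v)_y\|_2^2 .
$$
With (5.7), these give
$$
\sup_{t\ge T}\|(n,v)\|_2^2+\nu\int_T^t\|(n,v)_y\|_2^2+\nu^{5/3}\int_T^t\|v_{yy}\|_2^2\lesssim E_0^2. \tag{6.2}
$$

*Step 3: amplitude.* Fix an even integer $p\ge2+3/\delta$, and now let $r_\pm=v\pm n$. Define $\mathsf h=\sum_{j\le p/2}\mathsf h_j(n)v^{p-2j}$ by $\mathsf h_0=2$ and
$$
\rho\,\mathsf h_j''=(p-2j+2)(p-2j+1)h'\,\mathsf h_{j-1},\qquad \mathsf h_j(0)=\mathsf h_j'(0)=0 .
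$$
Then $\rho\,\mathsf h_{nn}=h'\mathsf h_{vv}$, so $\mathsf h$ is an entropy. Also $\mathsf h=r_+^p+r_-^p+O(|r|^{p+1})$. Therefore
$$
\frac d{dt}\int\mathsf h=-\frac{\nu p(p-1)}2\sum_\pm\int r_\pm^{p-2}\partial_yr_\pm(\partial_yr_\pm+\partial_yr_\mp)+O(\nu\bar a^{p-1}\|r_y\|_2^2).
$$
On the other hand,
$$
\frac d{dt}\int r_\pm^{p-1}n_y=(p-1)\int r_\pm^{p-2}\partial_yr_\pm\partial_yr_\mp+O\big(\bar a^{p-1}\|r_y\|_2^2+\nu\bar a^{p-2}\|v_{yy}\|_2\|r_y\|_2\big).
$$
Adding $\frac{\nu p}2\sum_\pm\int r_\pm^{p-1}n_y$ to $\int\mathsf h$ cancels the mixed terms. This correction is $O(\nu\bar b\bar a^{p-3}E_0^2)$. By (5.7) and (6.2),
$$
\int|r|^p\lesssim(\nu^\delta\bar a)^{p-2}E_0^2+\bar a^{p-2}\nu^{2/3-\delta}E_0^2=o(\bar a^{p+1}/\bar b).
$$
If $|(n,v)|\ge\bar a/2$ at some point, the gradient bound would force $\int|r|^p\gtrsim\bar a^{p+1}/\bar b$. So the first bound in (6.1) improves.

*Step 4: gradient.* The functions $\tilde r_\pm=r_\pm+\frac\nu2n_y$ satisfy
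$$
(\partial_t\pm\partial_y-\tfrac\nu2\partial_y^2)\tilde r_\pm=O(\bar a\bar b+\nu^2\Lambda^2\bar b)=O(\bar a\bar b).
$$
Apply Duhamel's formula from time $\max(T,t-\nu^{-1/3})$. The heat kernel bound gives
$$
\|\partial_y\tilde r_\pm(t)\|_\infty\lesssim\|\partial_y\tilde r_\pm(T)\|_\infty+\nu^{-1/3}\bar a+\nu^{-2/3}\bar a\bar b=o(\bar b).
$$

*Step 5: vorticity.* The function $\Omega=(W-\mu v_y)/\rho$ solves
$$
\rho(\Omega_t+v\Omega_y)=\mu(\Omega_y+\mathsf F)_y,\qquad |\mathsf F|\lesssim(|\Omega|+|n|)|n_y|+\nu|v_{yy}| .
$$
By (6.2), $\nu\int_T^t\|\mathsf F\|_2^2\le\nu^2$. Testing with $\Omega$ gives
$$
\|\Omega\|_2^2+\nu\int_T^t\|\Omega_y\|_2^2\lesssim M_2(T)^2+\nu^2=o(\nu^{1/2}). \tag{6.3}
$$
Testing with $(\pm\Omega-\|\Omega(T)\|_\infty)_+$ shows that this excess is $O(\nu)$ in $L^2$. As $|\Omega_y|\le1$, it is $O(\nu^{2/3})$ in $L^\infty$. Hence $|W|\lesssim\nu^{1/2+2\delta}$, and the bootstrap is closed. $\square$

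## 7. Proof of the main results

**Proof of Theorem 1.1.** By Lemma 3.2 and Propositions 5.1 and 6.1, (3.1) never fails. So the solution is global. We have
$$
M^*\lesssim t_*^{-2},\qquad b\lesssim\nu^{-1}t_*^{-4},\qquad M_2\le\nu^{\beta-C\delta}t^{1/2}.
$$
These bounds and (6.1) give (1.4) when $\delta$ and $c$ are small. For the last estimate, note that $e^{-c\nu^{1/3}t}\ge\nu^c$ for $t\le T$.

By (6.2) and (6.3), $\|\partial_y(n_0,v_0^2,\Omega)\|_2^2$ is integrable in time. Its derivative is bounded by Lemma 3.1, so it tends to zero. Interpolation and the decay of $\mathcal H$ give the convergence. $\square$

**Proof of Theorem 1.2.** A fixed constant in front of $\nu^\beta$ does not affect the preceding estimates. Put $t_2=\nu^{-\sqrt\delta}$ and $t_3=t_*t_2$. Since $\beta<5/6$, we have $t_3\le T$ for small $\delta$.

Consider first the inviscid linear solution. It has $W=0$ and is supported in $|y|\le C+t$. The pair $(n,\Pi v)$ follows the flat flow up to a term $O(k^2|\zeta|^{-3})\hat n$. By (4.6), its action stays comparable to the initial action.

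On bounded sets of initial frequencies, $|\hat v^1|\lesssim|(\hat n,\hat v^2)|/t$ for large $t$. So $\|(n,v^2)\|_2\gtrsim\nu^\beta t^{1/2}$, and Hölder's inequality gives $\|(n,v^2)\|_4\gtrsim\nu^\beta t^{1/4}$.

At time $t_2$, the true solution differs from this one by $O(t_2^C\nu^{2\beta})$, by Lemma 3.2 and Duhamel's formula. Hence $I=\sum_\pm\int\mathsf wR_\pm^4$ satisfies $I(t_2)\ge2\underline I(t_2)$, where
$$
\underline I(t)=c\,\nu^{4\beta}t_2\,(t/t_2)^{2-\delta}\ge\nu^{C\delta}t_2^{-1}M_2^4 .
$$

Suppose that $\|\nabla u\|_\infty\le\mathsf L:=\nu^{-1}t_*^{-4}t_2^{-2}$ up to time $t_3$. Then $|\partial_yR|\lesssim\mathsf L$. Using $\int R^2\partial_yR=0$, $\partial_yR\le3tM$ and $t^2M\lesssim t_*^4M_2^2$, we get
$$
\nu\int R^2(\partial_yR)^2\lesssim\nu\mathsf L\int R^2(\partial_yR)_+\lesssim\nu\mathsf L\,tMM_2^2\lesssim\frac{M_2^4}{t\,t_2^2}=o(\underline I/t).
$$
Lemmas 5.2 and 5.3, for mean-free data, give $t\|F_\pm\|_4+\|\mathbb P_0R_\pm\|_4=o(\underline I^{1/4})$ on $[t_2,t_3]$.

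So (5.13) yields $I'\ge(2-o(1))I/t$ as long as $I\ge\underline I$. Therefore $I(t_3)\ge\underline I(t_3)$. But (5.2) gives
$$
I(t_3)\lesssim M^2M_2^2\le t_2^{-5}M_2^4=o(\underline I(t_3)),
$$
a contradiction. Thus $\sup_t\|\nabla u\|_\infty\ge\mathsf L\ge\nu^{8\beta/5-1+\sigma}$ for small $\delta$. $\square$
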